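\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Reg}{\operatorname{Reg}}

\title{The marked length spectrum determines the volume\\ and the smooth geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every time-preserving topological conjugacy between contact Anosov flows is a $C^\infty$ diffeomorphism that preserves the contact form. There is no restriction on the dimension and no bunching hypothesis. Hence closed negatively curved manifolds with the same marked length spectrum have equal volumes and smoothly conjugate geodesic flows. The volume statement comes from a local identity between actions and volume for pairs of continuous Lagrangian foliations. This identity also gives equal volumes for real-analytic rank one manifolds with conjugate geodesic flows.
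\end{abstract}

\section{Introduction}\label{sec:intro}

The marked length spectrum of a closed negatively curved manifold assigns to each nontrivial conjugacy class of the fundamental group the length of the closed geodesic representing it. Burns and Katok conjectured that it determines the metric up to isometry \cite{BK}. This is known for surfaces \cite{Otal90,Croke}, when one of the metrics is locally symmetric \cite{Ham99}, and for sufficiently close metrics \cite{GL}.

The hypothesis can be expressed dynamically. Let $\alpha$ be a contact form on a closed connected manifold $N^{2n+1}$, with Reeb flow $\phi^t$ and contact volume $\mu=|\alpha\wedge(d\alpha)^n|$. All manifolds, forms and metrics are $C^\infty$. A \emph{conjugacy} to a second such flow is a homeomorphism $H:N\to N'$ with
\[
H\circ\phi^t=\phi'^{\,t}\circ H\qquad(t\in\R).
\]
In negative curvature the geodesic flow is an Anosov Reeb flow, and equal marked length spectra give a conjugacy \cite{Ham92}.

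This conjugacy comes with no differentiability. Two basic questions therefore precede the Burns--Katok conjecture: are the volumes equal, and is the conjugacy smooth? To our knowledge, both have remained open for general negatively curved manifolds of dimension at least three. We answer them for all contact Anosov flows.

\begin{theorem}[Smooth rigidity]\label{thm:main}
Let $(N,\alpha)$ and $(N',\alpha')$ be closed connected contact manifolds whose Reeb flows are Anosov. Every conjugacy $H:N\to N'$ is a $C^\infty$ diffeomorphism, and $H^*\alpha'=\alpha$.
\end{theorem}

\begin{corollary}[Marked lengths and volume]\label{cor:mls}
Let $M$ and $M'$ be closed connected manifolds of negative sectional curvature. Suppose that an isomorphism $\pi_1(M)\to\pi_1(M')$ identifies their marked length spectra. Then $\Vol(M)=\Vol(M')$, and the geodesic flows are conjugate by a $C^\infty$ diffeomorphism preserving the Liouville forms.
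\end{corollary}

The volume identity does not need uniform hyperbolicity. In nonpositive curvature, a unit vector is \emph{regular} if no nonzero parallel Jacobi field is orthogonal to its geodesic. Write $\Reg\subset SM$ for the set of regular vectors. The manifold has \emph{rank one} if this set is nonempty.

\begin{theorem}[Volume in rank one]\label{thm:rank-one}
Let $M$ and $M'$ be closed connected rank one manifolds of nonpositive curvature and dimension at least three. If their geodesic flows are conjugate, then $\mu(\Reg)=\mu'(\Reg')$. If in addition both metrics are real-analytic, then $\Vol(M)=\Vol(M')$.
\end{theorem}

Our volume statement is in the spirit of the shape--volume identity of Yuan \cite[Section~5]{Yuan}. For certain exact symplectic manifolds fibered by Lagrangian tori, it recovers the volume from the action classes of the fibers. Its proof first shows that the action map is injective, and then computes the volume in the resulting coordinates. A marked length spectrum is data of the same kind. The weak stable leaves are Lagrangian in $T^*M$, and the length of a closed geodesic is the action class of the leaf containing it.

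Our volume argument has two analogous steps. Our foliations are not differentiable and their leaves are not closed, so Gromov's intersection theorem and action--angle coordinates, which Yuan uses, are unavailable. We work instead on the \emph{graph} of the conjugacy. Section~\ref{sec:pairs} shows that the action of a small quadrilateral of leaves is nearly a quadratic form of split signature. In Section~\ref{sec:volume}, equality of these actions forces a linear projection to be injective on the graph. This gives Lipschitz coordinates in which the two volume forms coincide. Section~\ref{sec:c1} proves that the graph, and then the conjugacy, is $C^1$. Section~\ref{sec:smooth} obtains smoothness from a generating function.

\paragraph*{\normalfont\itshape Significance and scope.}
Feldman and Ornstein proved $C^1$ regularity for three-dimensional flows \cite{FO}. In higher dimensions, the regularity theorems of Hamenst\"adt \cite{Ham93} and of Gogolev and Rodriguez Hertz \cite{GRH} assume a $C^1$ Anosov splitting or a bunching condition. Croke and Kleiner showed that $C^1$ conjugate geodesic flows have equal volumes \cite{CK}. Hamenst\"adt obtained equal volumes from marked lengths when one of the two splittings is $C^1$, as happens under strict quarter pinching \cite{Ham99}. In general the splitting is only H\"older continuous, and this is all the transverse regularity we use.

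The contact hypothesis matters: de la Llave constructed nondifferentiable conjugacies between Anosov diffeomorphisms with the same periodic eigenvalues \cite{Llave}, and these can be suspended. We do not prove the Burns--Katok conjecture. Corollary~\ref{cor:mls} reduces it to the rigidity problem for smooth contact conjugacies. It also shows that marked lengths determine the Liouville entropy and the conjugacy class of the linearized Poincar\'e map of each closed geodesic.

\paragraph*{\normalfont\itshape Acknowledgment and AI disclosure.}
Several ingredients are borrowed. The action of a quadrilateral is Otal's symplectic cross-ratio \cite{Otal92}, also called the temporal distance. Its expansion is standard; see \cite[Appendix~B]{Liverani}. The quadratic form is Kanai's \cite{Kanai}. Lemma~\ref{lem:injective} uses Minty's parametrization of monotone sets \cite{Minty}, in the manner of McCann, Pass and Warren \cite{MPW}. Lemma~\ref{lem:journe} is a pointwise form of Journ\'e's lemma \cite{Journe} and uses his method of interpolation on grids. This paper was written by an AI system.

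\section{Lagrangian pairs and their actions}\label{sec:pairs}

Let $\omega$ be the standard symplectic form on $\R^{2n}$, and let $\lambda,\lambda'$ be smooth primitives of it. Our estimates are local, and their constants are uniform near the point under discussion. For a noninteger $\beta>0$, we write $C^\beta$ for the local H\"older class $C^{\lfloor\beta\rfloor,\,\beta-\lfloor\beta\rfloor}_{\mathrm{loc}}$.

\begin{definition}\label{def:pair}
A \emph{Lagrangian pair} on an open set $U\subset\R^{2n}$ consists of two continuous foliations $\cF_1,\cF_2$ with $C^1$ Lagrangian leaves, whose tangent planes $E_1(z),E_2(z)$ are transverse and continuous in $z$. It is a \emph{H\"older pair} if moreover $E_1,E_2$ are $C^\theta$ for some $\theta\in(0,1)$, and the local leaves are smooth and vary continuously in the $C^\infty$ topology.
\end{definition}

Near a point $z_0$, the local leaf $L_i(z)$ through $z$ is a graph of small slope over a fixed ball in $E_i(z_0)$. Thus, for $z,w$ near $z_0$, the leaves $L_1(z)$ and $L_2(w)$ meet in a single point $[z,w]$, at distance $O(|w-z|)$ from $z$. If $z,w$ lie on one local leaf, we write $\int_z^w\lambda$ for the integral along that leaf. By Stokes' theorem it does not depend on the path.

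\begin{definition}\label{def:action}
Let $U,U'$ carry Lagrangian pairs. A homeomorphism $h:U\to U'$ \emph{preserves actions} if it takes $\cF_i$ to $\cF_i'$ for $i=1,2$, and there is a continuous function $\tau$ on $U$ such that
\begin{equation}\label{eq:tau}
\tau(w)-\tau(z)=\int_z^w\lambda-\int_{h(z)}^{h(w)}\lambda'
\end{equation}
whenever $z,w$ are nearby points of one local leaf.
\end{definition}

The condition is independent of the primitives: adding $df$ to $\lambda$ and $df'$ to $\lambda'$ adds $f-f'\circ h$ to $\tau$. Conjugacies give such maps on local orbit spaces.

\begin{lemma}[Reduction to a transversal]\label{lem:reduction}
Let $H$ be a conjugacy between Reeb flows. Suppose that each flow preserves two continuous foliations with $C^1$ Legendrian leaves and continuous tangent planes, and that $H$ matches these foliations. Suppose also that the two tangent planes span the contact hyperplane at $x$ and at $H(x)$. Choose Darboux charts $(z,t)\in\R^{2n}\times\R$ at these points, with $\alpha=dt+\lambda$ and $\alpha'=dt+\lambda'$. Then the foliations project to Lagrangian pairs, and near $x$
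\begin{equation}\label{eq:local-form}
H(z,t)=\bigl(h(z),\,t+\tau(z)\bigr),
\end{equation}
where $h$ and $\tau$ are as in Definition~\ref{def:action}.
\end{lemma}

\begin{proof}
Both Reeb fields equal $\partial_t$, which gives \eqref{eq:local-form}. The foliations are invariant under translation in $t$, and projection to $\R^{2n}$ is an isomorphism on contact hyperplanes. So they project to transverse foliations, which $h$ matches. Along a Legendrian leaf we have $dt=-\lambda$, so its projection is Lagrangian. If $(z,t)$ and $(w,s)$ are nearby points of one local leaf, then
\[
s-t=-\int_z^w\lambda,\qquad
s+\tau(w)-t-\tau(z)=-\int_{h(z)}^{h(w)}\lambda'.
\]
Subtracting gives \eqref{eq:tau}.
\end{proof}

\begin{example}[Contact Anosov flows]\label{ex:anosov}
We use the following standard facts \cite{FH,LMM}. The strong stable and unstable foliations of a contact Anosov flow are Legendrian, and their tangent planes are H\"older continuous and span $\ker\alpha$. Their local leaves are smooth and vary continuously in the $C^\infty$ topology. The strong stable leaf of $x$ is
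\[
W^s(x)=\{y:\ d(\phi^tx,\phi^ty)\to0\text{ as }t\to+\infty\},
\]
and this convergence is exponential. The same holds for $W^u$ with time reversed. Since the flow preserves volume, every weak stable leaf $\bigcup_t\phi^tW^s(x)$ is dense, as is every weak unstable leaf.

A conjugacy is uniformly continuous, so it preserves $W^s$ and $W^u$. Lemma~\ref{lem:reduction} therefore applies at every point, and it produces H\"older pairs.
\end{example}

For nearby points $z,w$ of a Lagrangian pair, consider the loop
\[
z\longrightarrow[z,w]\longrightarrow w\longrightarrow[w,z]\longrightarrow z
\]
along local leaves, and let $A(z,w)$ be the integral of $\lambda$ over it. If $h$ preserves actions, then $h([z,w])=[h(z),h(w)]$. Summing \eqref{eq:tau} over the four sides gives
\begin{equation}\label{eq:equal-actions}
A'(h(z),h(w))=A(z,w).
\end{equation}
Define a quadratic form on $\R^{2n}$ by
\[
Q_z(v_1+v_2)=\omega(v_1,v_2),\qquad v_i\in E_i(z).
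\]
It has signature $(n,n)$, because $\omega$ pairs $E_1(z)$ perfectly with $E_2(z)$.

\begin{lemma}[Action of a small quadrilateral]\label{lem:quadrilateral}
Let $\varepsilon$ be a nondecreasing local modulus of continuity for $E_1$ and $E_2$. With $r=|w-z|$,
\[
|A(z,w)-Q_z(w-z)|\le C\,\varepsilon(Cr)\,r^2 .
\]
\end{lemma}

\begin{proof}
Put $z_1=[z,w]$, $z_2=[w,z]$ and $\delta=\varepsilon(Cr)$, and write $w-z=v_1+v_2$ with $v_i\in E_i(z)$. Each local leaf is a graph, so we may parametrize each side of the loop on $[0,1]$ as the lift of a straight segment. Its velocity is then $O(r)$, and differs by $O(\delta r)$ from a constant vector in $E_1(z)$ or $E_2(z)$. By transversality,
\[
z_1-z=v_1+O(\delta r),\qquad z_2-z=v_2+O(\delta r).
\]
Replacing the sides by their chords changes the integral by $O(\delta r^2)$, by Stokes' theorem. The resulting polygon has symplectic area
\[
\tfrac12\,\omega(w-z,\,z_2-z_1)
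=\tfrac12\,\omega(v_1+v_2,\,v_2-v_1)+O(\delta r^2)
=\omega(v_1,v_2)+O(\delta r^2).\qedhere
\]
\end{proof}

\section{The action--volume identity}\label{sec:volume}

Fix an action-preserving homeomorphism $h:U\to U'$ between Lagrangian pairs, and let $G\subset\R^{2n}\times\R^{2n}$ be its graph. For $Z=(z,h(z))\in G$, put
\[
\cQ_Z(v,v')=Q_z(v)-Q'_{h(z)}(v').
\]
This form has signature $(2n,2n)$ and is continuous in $Z$. Let $\varepsilon$ be a modulus of continuity for both pairs. By \eqref{eq:equal-actions} and Lemma~\ref{lem:quadrilateral}, nearby points $Z,W\in G$ satisfy
\begin{equation}\label{eq:null}
|\cQ_Z(W-Z)|\le C\,\varepsilon(C|W-Z|)\,|W-Z|^2 .
\end{equation}
The distance $|W-Z|$ dominates both $|w-z|$ and $|h(w)-h(z)|$. For this reason \eqref{eq:null} requires no regularity of $h$.

Fix $Z_0\in G$, and choose linear coordinates $(a,b)\in\R^{2n}\times\R^{2n}$ in which $\cQ_{Z_0}=|a|^2-|b|^2$.

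\begin{lemma}[Injectivity]\label{lem:injective}
The coordinate $a$ is injective on a neighborhood of $Z_0$ in $G$. This neighborhood has the form $\{b=F(a),\ a\in D\}$, where $D\subset\R^{2n}$ is open and $F$ is $2$-Lipschitz.
\end{lemma}

\begin{proof}
Let $Z,W\in G$ be close to $Z_0$, and write $W-Z=(\Delta a,\Delta b)$. By \eqref{eq:null} and the continuity of $\cQ$,
\[
\bigl|\,|\Delta a|^2-|\Delta b|^2\bigr|\le\tfrac35\bigl(|\Delta a|^2+|\Delta b|^2\bigr).
\]
Hence $|\Delta b|\le2|\Delta a|$, which gives injectivity and the Lipschitz bound. The map $z\mapsto a(z,h(z))$ is thus a continuous injection of an open subset of $\R^{2n}$ into $\R^{2n}$. Its image $D$ is open by invariance of domain.
\end{proof}

In the original coordinates, write the point of $G$ over $a\in D$ as
\[
Z(a)=(\zeta(a),\zeta'(a)).
\]
The maps $\zeta$ and $\zeta'=h\circ\zeta$ are Lipschitz homeomorphisms onto open sets.

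\begin{proposition}[Action--volume identity]\label{prop:volume}
The function $\tau\circ\zeta$ is locally Lipschitz, and almost everywhere on $D$
\begin{equation}\label{eq:forms}
d(\tau\circ\zeta)=\zeta^*\lambda-\zeta'^*\lambda',\qquad \zeta^*\omega=\zeta'^*\omega .
\end{equation}
Consequently $h$ preserves the measure $|\omega^n|$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:tau} from $z$ to $[z,w]$ and from $[z,w]$ to $w$. All four integrals may be taken along paths of length $O(|W-Z|)$. Since $\lambda$ and $\lambda'$ are smooth,
\[
\tau(w)-\tau(z)=\lambda_z(w-z)-\lambda'_{h(z)}\bigl(h(w)-h(z)\bigr)+O(|W-Z|^2).
\]
So $\tau\circ\zeta$ is locally Lipschitz, and the first identity holds wherever $F$ is differentiable. Pullback by a Lipschitz map commutes with $d$ in the sense of distributions, as one sees by mollifying the map. Differentiating the first identity therefore gives the second.

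Taking $n$th powers gives $\zeta^*\omega^n=\zeta'^*\omega^n$ almost everywhere. For a Borel set $B\subset D$, the area formula for injective Lipschitz maps now yields
\[
\int_{\zeta(B)}|\omega^n|=\int_B|\zeta^*\omega^n|
=\int_B|\zeta'^*\omega^n|=\int_{h(\zeta(B))}|\omega^n|.
\]
Countably many sets $\zeta(D)$ cover $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank-one}]
We recall two facts about closed rank one manifolds \cite{BB,Eberlein,Knieper}. First, $\Reg$ is open, dense and invariant, and the flow is ergodic for $\mu|_{\Reg}$. Second, the unit normal fields of horospheres form continuous flow-invariant stable and unstable foliations of $S\widetilde M$. Their leaves are $C^1$ and Legendrian. Their tangent planes are continuous, and they span the contact hyperplane at regular vectors.

Since the dimension is at least three, $S\widetilde M$ is the universal cover of $SM$. The conjugacy $H$ lifts to a uniformly continuous conjugacy $\widetilde H$. We check that it preserves the stable foliation.

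Let $v$ lift a regular forward recurrent vector, and let $w$ lie on its stable leaf. The distance between their geodesics is convex and bounded for $t\ge0$, hence nonincreasing. If its limit were positive, recurrence would produce a distinct geodesic parallel to that of $v$. The two would bound a flat strip, contradicting regularity. So the orbits of $v$ and $w$ approach each other, as in \cite{Knieper}. The same is then true of $\widetilde H(v)$ and $\widetilde H(w)$, which therefore lie on one stable leaf.

Such vectors $v$ are dense by Poincar\'e recurrence. Lying on one stable leaf is a closed relation, by continuity of Busemann functions. Hence $\widetilde H$ maps every stable leaf into a stable leaf. The argument also applies to unstable leaves and to $H^{-1}$.

The set $V=\Reg\cap H^{-1}(\Reg')$ is open, dense and invariant, and Lemma~\ref{lem:reduction} applies at each of its points. In a Darboux chart $\mu=|dt\wedge\omega^n|$. So \eqref{eq:local-form}, Proposition~\ref{prop:volume} and Fubini's theorem show that $H$ preserves volume on $V$. By ergodicity on both sides,
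\[
\mu(\Reg)=\mu(V)=\mu'(H(V))=\mu'(\Reg').
\]

Suppose now that the metric is real-analytic, with curvature tensor $R$. Put $R_k(v)=(\nabla_v^kR)(\,\cdot\,,v)v$, acting on $v^\perp$. A parallel field $Y$ along a geodesic $c$ is a Jacobi field exactly when $R(Y,\dot c)\dot c\equiv0$. By analyticity, $v$ is regular exactly when the operators $R_k(v)$, $k\ge0$, have trivial common kernel. At one fixed regular vector, finitely many of them suffice, say those with $k\le k_0$. Then
\[
v\longmapsto\det\sum_{k\le k_0}R_k(v)^*R_k(v)
\]
is a nonzero analytic function on the connected manifold $SM$, and it vanishes outside $\Reg$. Thus $\Reg$ has full measure. Finally, $\mu(SM)$ is a dimensional constant times $\Vol(M)$.
\end{proof}

\section{Differentiability of the conjugacy}\label{sec:c1}

We now assume that both pairs are H\"older, with a common exponent $\theta\in(0,1)$. Regularity will be detected by polynomial approximation \cite{Campanato}.

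\begin{theorem}[Campanato]\label{thm:campanato}
Let $\beta>0$ be a noninteger, and let $u$ be a continuous function on an open subset of $\R^m$. Suppose that on each small ball $B(z,r)$ some polynomial of degree at most $\lfloor\beta\rfloor$ differs from $u$ by at most $Cr^\beta$, locally uniformly in $z$. Then $u\in C^\beta$.
\end{theorem}

\begin{lemma}[Regularity of the graph]\label{lem:graph}
After shrinking $D$, the maps $F$, $\zeta$, $\zeta'$ and $\tau\circ\zeta$ are $C^{1+\theta}$, and \eqref{eq:forms} holds everywhere.
\end{lemma}

\begin{proof}
Let $Z=Z(a)$, $W=Z(a+v)$ and $W'=Z(a+v')$, where $|v|,|v'|\le r$. These points are at mutual distance $O(r)$, so $\cQ_W-\cQ_Z=O(r^\theta)$. By \eqref{eq:null}, the form $\cQ_Z$ is $O(r^{2+\theta})$ on each of $W-Z$, $W'-Z$ and $W'-W$. By polarization, the associated bilinear form satisfies
\[
\cQ_Z(W-Z,\,W'-Z)=O(r^{2+\theta}).
\]
Let $e_1,\dots,e_{2n}$ be the standard basis. In the coordinates $(a,b)$, put
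\[
Y_i=\frac{Z(a+re_i)-Z(a)}r=(e_i,f_i),\qquad |f_i|\le2 .
\]
The preceding estimate gives
\begin{equation}\label{eq:polarized}
\cQ_Z(Y_i,Y_j)=O(r^\theta),\qquad \cQ_Z(W-Z,Y_i)=O(r^{1+\theta}).
\end{equation}
Take $r$ small and $Z$ close to $Z_0$. Then $\cQ_Z$ is close to $|a|^2-|b|^2$, and the first relation says that the $f_i$ are nearly orthonormal. The second relation has the form
\[
B_1v-B_2\bigl(F(a+v)-F(a)\bigr)=O(r^{1+\theta}),
\]
where the matrices $B_1,B_2$ depend only on $a$ and $r$. The matrix $B_2$ is close to the one with rows $f_i$, so its inverse is uniformly bounded. Therefore
\[
|F(a+v)-F(a)-B_2^{-1}B_1v|\le Cr^{1+\theta}\qquad(|v|\le r).
\]
Theorem~\ref{thm:campanato} shows that $F$ is $C^{1+\theta}$, and hence so are $\zeta$ and $\zeta'$. The remaining assertions follow from \eqref{eq:forms}.
\end{proof}

A homeomorphism with a $C^1$ graph may still have critical points, as $x\mapsto x^3$ does. We use the dynamics to exclude them.

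\begin{proposition}[Differentiability]\label{prop:c1}
Under the hypotheses of Theorem~\ref{thm:main}, the conjugacy $H$ is a $C^{1+\theta}$ diffeomorphism and $H^*\alpha'=\alpha$.
\end{proposition}

\begin{proof}
By \eqref{eq:local-form}, the graph $\widehat G\subset N\times N'$ of $H$ is locally parametrized by
\[
(a,t)\longmapsto\bigl(\zeta(a),\ t,\ \zeta'(a),\ t+\tau(\zeta(a))\bigr).
\]
Lemma~\ref{lem:graph} shows that $\widehat G$ is a compact embedded $C^{1+\theta}$ submanifold. Its projections $\pi,\pi'$ to $N,N'$ are $C^{1+\theta}$ homeomorphisms. By \eqref{eq:forms},
\begin{equation}\label{eq:global-forms}
\pi^*\alpha=\pi'^*\alpha',\qquad \pi^*d\alpha=\pi'^*d\alpha'.
\end{equation}

Give $\widehat G$ the metric induced by a Riemannian metric on $N\times N'$. Let $J\ge0$ be the norm of $\pi^*(\alpha\wedge(d\alpha)^n)$. By \eqref{eq:global-forms}, $K=\{J=0\}$ is the critical set of both $\pi$ and $\pi'$. It is compact and invariant under the product flow. It is a proper subset of $\widehat G$ by Sard's theorem. It suffices to prove that $K$ is empty, since $H=\pi'\circ\pi^{-1}$.

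Let $\Phi$ be the time-one map of the product flow on $\widehat G$, and let $e^\psi$ be its Jacobian. Both $J$ and $\psi$ are $\theta$-H\"older. Since $\phi^1$ preserves contact volume,
\begin{equation}\label{eq:cocycle}
J=e^\psi\,(J\circ\Phi).
\end{equation}

Suppose that $X=(x,H(x))\in K$. The set $\pi(\widehat G\setminus K)$ is nonempty, open and invariant, and the weak stable leaf of $x$ is dense. So there is $y\in W^s(x)$ with $Y=(y,H(y))\notin K$. As $H(y)\in W^s(H(x))$, the distance from $\Phi^kY$ to $\Phi^kX$ decays exponentially. Since $J(\Phi^kX)=0$, the numbers $J(\Phi^kY)$ also decay exponentially. By H\"older continuity and \eqref{eq:cocycle}, there is $c>0$ with
\[
\sum_{j<k}\psi(\Phi^jX)=\sum_{j<k}\psi(\Phi^jY)+O(1)
=\log\frac{J(Y)}{J(\Phi^kY)}+O(1)\ge ck-O(1).
\]
Thus the forward averages of $\psi$ have positive lower limit at every point of $K$.

If $K$ is nonempty, it carries a $\Phi$-invariant probability measure $\nu$, and Birkhoff's theorem gives $\int\psi\,d\nu>0$. Now repeat the argument with unstable leaves and with $\Phi^{-1}$, whose Jacobian is $e^{-\psi\circ\Phi^{-1}}$. This gives $\int\psi\,d\nu<0$, a contradiction.
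\end{proof}

\section{Higher regularity}\label{sec:smooth}

We do not yet know that $h$ is smooth along the leaves, so Journ\'e's lemma does not apply to it. However, along each leaf a generating function of $h$ agrees to first order with a smooth function. The following lemma turns this into a gain of regularity.

\begin{lemma}[Approximation along two foliations]\label{lem:journe}
Fix a H\"older pair near $z_0$, a noninteger $\gamma>1$, a constant $K$ and a small radius $\rho$. Put $d=\lfloor\gamma\rfloor$. There are constants $C,r_0>0$ such that the following holds for all $z$ near $z_0$.

Let $u$ be a function on $B(z,\rho)$. Suppose that for each local leaf $L$ of either foliation there is a function $u_L$ on $B(z,\rho)$ with
\[
\|u_L\|_{C^{d+1}}\le K,\qquad
|u(w)-u_L(w)|\le K|w-z|^\gamma\quad\text{for }w\in L\cap B(z,\rho).
\]
Then for every $r\le r_0$ there is a polynomial $R$ of degree at most $d$, with coefficients bounded by $C$, such that $|u-R|\le Cr^\gamma$ on $B(z,r)$.
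\end{lemma}

\begin{proof}
Choose affine coordinates $(x,y)$ centered at $z$, with $E_1(z)=\R^n\times0$ and $E_2(z)=0\times\R^n$. Their distortion can be bounded uniformly in $z$. Write $I_r=[-r,r]^{2n}$. For small $r$, the leaves meeting $I_{r/2}$ cross $I_r$ as graphs over $[-r,r]^n$, in $x$ for $\cF_1$ and in $y$ for $\cF_2$. These graphs have slope $O(r^\theta)$ and bounded $C^{d+1}$ norm.

We first improve a given approximation. Let $R$ be a polynomial of degree at most $d$, and let $\|R\|$ be the largest absolute value of its coefficients. Put
\[
v=u-R,\qquad e=\sup_{I_r}|v|,\qquad \eta=(K+\|R\|)\,r^\gamma .
\]
Consider one of the above leaves $L$ of $\cF_1$. Taylor's theorem for $(u_L-R)|_L$ gives a polynomial $T(x)$ of degree at most $d$ with $v=T+O(\eta)$ on $L\cap I_r$. Then $|T|=O(e+\eta)$ on $[-r,r]^n$, and hence $|\nabla T|=O((e+\eta)/r)$ there. In particular, moving the argument of $T$ by $O(r^{1+\theta})$ changes its value by $O(r^\theta e+\eta)$. The same statements hold for $\cF_2$ in the variable $y$.

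Let $(c_i)$ be the evenly spaced product grid of $(d+1)^n$ points in $[-r/2,r/2]^n$. Its Lagrange interpolation polynomials $\ell_i$ are bounded on $[-r,r]^n$ independently of $r$. For $w=(x,y)\in I_{r/2}$, put
\[
w_i=[w,(c_i,0)],\qquad w_{ij}=[(0,c_j),(c_i,0)].
\]
The bound on slopes gives $w_i=(c_i,y)+O(r^{1+\theta})$ and $w_{ij}=(c_i,c_j)+O(r^{1+\theta})$. Interpolating first on $L_1(w)$ and then on each $L_2((c_i,0))$, we obtain
\begin{align*}
v(w)&=\sum_i\ell_i(x)\,v(w_i)+O(r^\theta e+\eta)\\
&=\sum_{i,j}\ell_i(x)\ell_j(y)\,v(w_{ij})+O(r^\theta e+\eta).
\end{align*}
The points $w_{ij}$ do not depend on $w$. So the last sum is a polynomial $\Pi(x,y)$ of bounded degree, with $|\Pi|=O(e)$ on $I_r$. Its coefficients of degree $k$ are $O(er^{-k})$.

Let $R^+$ be the sum of $R$ and the terms of $\Pi$ of total degree at most $d$. For $0<\kappa\le1/2$ we have proved
\begin{equation}\label{eq:step}
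\sup_{I_{\kappa r}}|u-R^+|\le C_1(\kappa^{d+1}+r^\theta)\,e+C_1\eta,
\qquad
\|R^+\|\le\|R\|+C_1e\,r^{-d},
\end{equation}
where $C_1$ does not depend on $\kappa$.

Since $\gamma<d+1$, we may fix $\kappa$ with $C_1\kappa^{d+1-\gamma}\le1/4$, and then a small $s_0$ with $C_1s_0^\theta\kappa^{-\gamma}\le1/4$. Starting with $R_0=0$, apply \eqref{eq:step} at the scales $s_k=\kappa^ks_0$ to define $R_{k+1}=R_k^+$. Set
\[
a_k=s_k^{-\gamma}\sup_{I_{s_k}}|u-R_k|,\qquad b_k=K+\|R_k\|,\qquad C_2=C_1\kappa^{-\gamma}.
\]
Then
\[
a_{k+1}\le\tfrac12a_k+C_2b_k,\qquad b_{k+1}\le b_k+C_1s_k^{\gamma-d}a_k .
\]
Thus $m_k=\max(a_k,2C_2b_k)$ satisfies $m_{k+1}\le(1+2C_1C_2s_k^{\gamma-d})\,m_k$. The hypothesis bounds $|u|$, and hence $m_0$. Since $\gamma>d$, the series $\sum s_k^{\gamma-d}$ converges, so the $m_k$ are uniformly bounded. This proves the assertion at the scales $s_k$, and therefore at all small scales.
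\end{proof}

\begin{proposition}[Gain of regularity]\label{prop:bootstrap}
Let $h$ be an action-preserving $C^\beta$ diffeomorphism between H\"older pairs, where $\beta>1$ is a noninteger. Then $h\in C^{\gamma-1}$ for every noninteger $\gamma$ with $2<\gamma\le2\beta$.
\end{proposition}

\begin{proof}
The map $h$ is symplectic by \eqref{eq:forms}. Fix $z_0$. Finitely many Lagrangian subspaces always have a common Lagrangian complement. So we may choose affine Darboux coordinates $(q,p)$ at $z_0$ such that the $p$-plane is transverse to $E_1$ and $E_2$. We then choose $(q',p')$ at $h(z_0)$ such that the $p'$-plane is transverse to $E_1'$, to $E_2'$, and to the image of the $p$-plane under $Dh(z_0)$. Take $\lambda=p\,dq$ and $\lambda'=p'\,dq'$.

The last transversality condition makes
\[
\chi(z)=\bigl(q(z),\,q'(h(z))\bigr)
\]
a $C^\beta$ diffeomorphism near $z_0$. Put $S=\tau\circ\chi^{-1}$. Since $d\tau=\lambda-h^*\lambda'$,
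\begin{equation}\label{eq:generating}
\chi^{-1}(q,q')=(q,\ \partial_qS),\qquad
h\circ\chi^{-1}(q,q')=(q',\ -\partial_{q'}S).
\end{equation}
In particular $S\in C^{\beta+1}\subset C^2$.

Each local leaf $L$ near $z_0$, from either foliation, is a graph $p=df_L(q)$ over a fixed ball. The corresponding leaf near $h(z_0)$ is a graph $p'=dg_L(q')$. Define
\[
S_L(q,q')=f_L(q)-g_L(q')+c_L .
\]
By \eqref{eq:tau}, the constant $c_L$ can be chosen so that $S_L=S$ on $\chi(L)$. The functions $S_L$ are then bounded in every $C^k$ norm, uniformly in $L$, on a fixed ball about $\chi(z_0)$. By \eqref{eq:generating}, the full differentials of $S$ and $S_L$ also agree at each point of $\chi(L)$. Taylor's theorem therefore gives
\begin{equation}\label{eq:tangency}
|S(m)-S_L(m)|\le C\,|m-\chi(w)|^2
\end{equation}
for all $w\in L$ near $z_0$ and all $m$ near $\chi(z_0)$.

For $z$ near $z_0$, let $P_z$ be the Taylor polynomial of $\chi$ at $z$ of degree $\lfloor\beta\rfloor$. Then
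\[
|P_z(w)-\chi(w)|\le C|w-z|^\beta .
\]
The coefficients of $P_z$ and the matrix $DP_z(z)^{-1}$ are uniformly bounded. So, for a fixed small $\rho$, the map $P_z$ is a diffeomorphism on $B(z,\rho)$. Its image contains a ball of fixed radius about $\chi(z)$, and its inverse is bounded in every $C^k$ norm, uniformly in $z$.

Put $u=S\circ P_z$ and $u_L=S_L\circ P_z$. Taking $m=P_z(w)$ in \eqref{eq:tangency} gives
\[
|u(w)-u_L(w)|\le C|w-z|^{2\beta}\le C|w-z|^\gamma\qquad(w\in L\cap B(z,\rho)).
\]
For every small $r$, Lemma~\ref{lem:journe} provides a polynomial $R$ of bounded degree and coefficients with $|u-R|\le Cr^\gamma$ on $B(z,r)$. Hence $|S-R\circ P_z^{-1}|\le Cr^\gamma$ on $B(\chi(z),r/C)$. Replacing $R\circ P_z^{-1}$ by its Taylor polynomial of degree $\lfloor\gamma\rfloor$ at $\chi(z)$ adds an error $O(r^\gamma)$.

All constants are uniform in $z$, so $S\in C^\gamma$ by Theorem~\ref{thm:campanato}. By \eqref{eq:generating}, both $\chi^{-1}$ and $h\circ\chi^{-1}$ are $C^{\gamma-1}$. Since $\gamma-1>1$, the inverse function theorem in H\"older classes gives $\chi\in C^{\gamma-1}$, and so $h\in C^{\gamma-1}$.
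\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:c1}, $H$ is a $C^{1+\theta}$ diffeomorphism with $H^*\alpha'=\alpha$. By Example~\ref{ex:anosov}, it has locally the form \eqref{eq:local-form}, where $h$ is an action-preserving $C^{1+\theta}$ diffeomorphism between H\"older pairs. If $h\in C^\beta$ with $\beta>1$, Proposition~\ref{prop:bootstrap} gives $h\in C^{\beta'}$ for some noninteger $\beta'$ with $\beta'-1\ge\frac32(\beta-1)$. By iteration, $h$ is $C^\infty$. So is $\tau$, because $d\tau=\lambda-h^*\lambda'$. Thus $H$ is smooth, and its inverse is smooth by the inverse function theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mls}]
The geodesic flows are the Reeb flows of the Liouville forms, and they are Anosov. Since the marked length spectra agree, they are conjugate \cite{Ham92}. By Theorem~\ref{thm:main}, the conjugacy is smooth and preserves the Liouville forms. In particular $\dim M=\dim M'$ and $\mu(SM)=\mu'(SM')$, which gives $\Vol(M)=\Vol(M')$.
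\end{proof}

\end{document}
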